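\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\E{\mathbb{E}}
\def\T{\mathbf{T}}
\def\Z{\mathbf{Z}}
\def\R{\mathbf{R}}
\def\VC{\mathcal{V}}
\def\WC{\mathcal{W}}
\def\EC{\mathcal{E}}
\def\FC{\mathcal{F}}
\def\GC{\mathcal{G}}
\def\DC{\mathcal{D}}
\def\RC{\mathcal{R}}
\def\TC{\mathcal{T}}
\def\dd{\mathsf{d}}
\def\mm{\mathsf{m}}
\def\al{\alpha}
\def\de{\delta}
\def\ga{\gamma}
\def\om{\omega}
\def\pa{\partial}
\def\ve{\varepsilon}
\def\La{\Lambda}
\DeclareMathOperator{\dv}{div}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\centerline{\Large \bf Mean Field Games and Exclusion Processes}
\bigskip
\begin{center}
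Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study a game of $N$ agents who fill a positive fraction of a lattice of dimension $d\ge 2$, control their own jump rates and cannot share a site. The interaction does not become weak as $N\to\infty$. We show that, on every time horizon and with no monotonicity or smallness assumption, the limits of closed-loop $\epsilon$-Nash equilibria are exactly the weak solutions of a forward-backward system whose coefficients come from the self-diffusion corrector of a tagged particle. This system is always solvable, and the deterministic limits are exactly its ordinary solutions. A common continuous feedback on an agent's own position is never an approximate equilibrium, unless it prescribes no effort at all.
\end{abstract}

\section{Introduction}

\subsection{Main objectives}

Mean field game (MFG) theory, due to Lasry and Lions \cite{LL} and to Huang, Malham\'e and Caines \cite{HMC}, replaces a large game by a forward equation for the distribution of the agents, coupled with a backward equation for the value of one of them. Kolokoltsov, Li and Yang \cite{KLY} proposed it as a general methodology for Markov systems. The dynamic law of large numbers defines a nonlinear Markov process, a tagged agent optimizes against it, and a consistent solution should be an approximate equilibrium of the finite game. They developed this for L\'evy-Khintchine generators depending smoothly on the empirical measure. For weakly interacting diffusions, all limits of closed-loop approximate equilibria were later identified by Lacker \cite{La} and by Lacker and Le Flem \cite{LLF}.

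In these works the effect of one agent on another vanishes in the limit. Crowds, a standard application of the theory, are different: a neighbour blocks a step completely. MFG systems for crowds are therefore postulated, often with the mobility $\rho(1-\rho)$ borrowed from the exclusion process \cite{BDMW}. We know of no published derivation of such a system from a game of agents who block each other.

Here we establish the MFG methodology, in both directions and for arbitrary horizons, for the simple exclusion process. Three new features appear. The limiting generator cannot be read off from the model and is given by a cell problem. The agents can push one another, so that rewards and punishments between neighbours have to be ruled out. Finally, equilibrium strategies must depend on the local configuration, although the limiting equations involve only the density.

\subsection{The basic setting}

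Fix $d\ge2$, $K>0$ and $T>0$, and let $L\ge 2K$ be a large integer. There are $N=N_L$ agents at distinct sites $x_1,\dots,x_N$ of $(\Z/L\Z)^d$. We write $\om=(x_1,\dots,x_N)$, denote by $\eta(x)\in\{0,1\}$ the occupation numbers, and put
\[
X_j=x_j/L\in\T^d,\qquad \eta^j(y)=\eta(x_j+y),\qquad \mu^L_t=L^{-d}\sum_j\de_{X_j(t)}.
\]
The letter $e$ runs over the $2d$ unit lattice vectors. If $x_j+e$ is empty, agent $j$ chooses an {\it effort} $\al_{j,e}\in[-K,K]$ and jumps there with rate $L(L+\al_{j,e})$. Otherwise the jump is impossible and we set $\al_{j,e}=0$. The agent minimizes
\[
J_j=\E\Big[\int_0^T\big(\tfrac12|\al_j|^2+F(X_j,\mu^L_t,\eta^j)\big)dt+G(X_j(T),\mu^L_T)\Big].
\]
We assume throughout that $F$ and $G$ are continuous in $(x,\mu)$, for the weak topology on measures of mass at most one, that $F$ depends on finitely many coordinates of $\eta^j$, and that $\sup_\mu\|G(\cdot,\mu)\|_{C^2}<\infty$. The initial positions are exchangeable, and $\mu^L_0\to\rho_0\,dx$ in probability, where $\rho_0\in C^2(\T^d)$ and $0<\rho_0<1$.

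A {\it profile} is a space with a filtration $(\FC^L_t)$ carrying predictable efforts and an adapted process $\om(t)$ whose jumps occur one at a time with the above intensities. A {\it deviation} of agent $j$ is another predictable effort $\al_j'$. Its cost $J_j(\al_j')$ is computed with $\al'_j$ in place of $\al_j$ and under the measure with density $\La_j(T)$, where
\begin{equation}\label{Lam}
d\La_j(t)=\La_j(t-)\sum_e\frac{\al'_{j,e}-\al_{j,e}}{L+\al_{j,e}}\,d\tilde N_{j,e}(t),\qquad \La_j(0)=1,
\end{equation}
and $\tilde N_{j,e}$ is the compensated number of jumps of $j$ in direction $e$. When the efforts are functions of the whole history and of a public signal, this measure is the law of the game in which $j$ alone changes strategy, by Girsanov's theorem. So all closed-loop strategies are covered, symmetric or not.

A sequence of profiles is {\it asymptotically Nash} if no deviation lowers the cost of any agent by more than $\epsilon_L$, where $\epsilon_L\to0$. Exact equilibria exist for each $L$, because the dynamic programming equations form a locally Lipschitz system of ODEs with a bounded solution.

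The macroscopic state of the game is $\Xi^L=(\mu^L,V^L,W^L)$, where
\[
V^L=L^{-d}\sum_{j,e}\al_{j,e}\,e\,\de_{X_j(t)}dt,\qquad W^L=L^{-d}\sum_j\tfrac12|\al_j|^2\de_{X_j(t)}dt
\]
are measures on $Q=[0,T]\times\T^d$. They record the driven current and the cost of effort.

\subsection{The limiting system and the strategy for its justification}

Consider configurations $\eta$ on $\Z^d\setminus\{0\}$, seen from a tagged particle at $0$. Let $E_r$ be the Bernoulli expectation with density $r\in(0,1)$. A {\it move} $m$ is either a jump $e$ of the tagged particle to an empty site, followed by recentring, or a jump $(y,z)$ of another particle to an empty neighbouring site. Its result is $\eta^m$.

A {\it flux} is a function $\theta(\eta,m)$ that vanishes on impossible moves and satisfies $\theta(\eta^m,m^{-1})=-\theta(\eta,m)$. A function is {\it local} if it depends on finitely many sites. A local flux must in addition vanish for all but finitely many $m$. Put
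\[
\|\theta\|_r^2=\tfrac12E_r\sum_m\theta(\eta,m)^2,\quad \dv\theta(\eta)=\sum_m\theta(\eta,m),\quad \mm_r(\theta)=\tfrac12E_r\sum_e\theta(\eta,e)e .
\]
The gradient of a local function is the flux $Df(\eta,m)=f(\eta^m)-f(\eta)$, and $\langle\theta,Df\rangle_r=-E_r[f\dv\theta]$ for local $\theta$. For $p\in\R^d$, let $\dd^p$ be the flux equal to $p\cdot e$ on the possible moves $e$ and to zero on all other moves.

Let $\xi^p_r$ be the projection of $\dd^p$ on the orthogonal complement of the gradients. By lattice symmetry,
\[
\|\xi^p_r\|_r^2=\inf_f\|\dd^p+Df\|_r^2=S(r)|p|^2,\qquad \mm_r(\xi^p_r)=S(r)p .
\]
Here $S$ is the {\it self-diffusion coefficient}. For $d\ge2$ it is known to be positive on $[0,1)$ \cite{KV,Sp} and of class $C^\infty$ on $[0,1]$ \cite{LOV}.

Let $\hat a(z)=\max(-K,\min(K,-z))$, which minimizes $\frac12a^2+az$ over $[-K,K]$. Define
\[
\VC(r,p)=rE_r\sum_e\hat a(\xi^p_r(\eta,e))\,e,\qquad \WC(r,p)=\frac r2E_r\sum_e\hat a(\xi^p_r(\eta,e))^2 .
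\]
Given fields $V$ and $W$, consider the equations
\begin{gather}
\pa_t\rho=\Delta\rho-\nabla\cdot V,\qquad\rho(0)=\rho_0,\label{fw}\\
\rho\,\pa_tU+\nabla\cdot(\rho S(\rho)\nabla U)+(V-\nabla\rho)\cdot\nabla U+W+\rho\bar F=0,\qquad U(T)=G(\cdot,\rho(T)),\label{bw}
\end{gather}
where $\bar F(t,x)=E_{\rho(t,x)}F(x,\rho(t),\eta)$. We understand \eqref{fw} in the sense of distributions, with $0<\rho<1$. We solve \eqref{bw} in $W^{2,1}_q(Q)$, with $q=2d+4$.

\begin{definition}
A {\rm solution} is a pair $(\rho,U)$ satisfying \eqref{fw}, \eqref{bw} with $V=\VC(\rho,\nabla U)$ and $W=\WC(\rho,\nabla U)$. A {\rm weak solution} is a pair of random fields $(\rho,p)$ such that \eqref{fw} holds a.s. with $V=\VC(\rho,p)$, and the pathwise solution $U$ of \eqref{bw} with $W=\WC(\rho,p)$ satisfies
\begin{equation}\label{cons}
p(t,\cdot)=\E[\nabla U(t,\cdot)\,|\,\GC_t]\quad\text{for a.e. }t .
\end{equation}
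Here $\GC_t$ is generated by the restrictions of $\rho$ and $p$ to $[0,t]\times\T^d$, as elements of $L^2$.
\end{definition}

Every solution gives a weak solution with $p=\nabla U$.

\begin{remark}
As $K\to\infty$, $\VC\to-2rS(r)p$ and $\WC\to r\kappa(r)|p|^2$, where $\kappa\le S$ is the part of $S$ carried by the moves of the tagged particle. With these limiting coefficients the system reads
\begin{align*}
\pa_t\rho&=\Delta\rho+2\nabla\cdot(\rho S(\rho)\nabla U),\\
-\pa_tU&=\rho^{-1}\nabla\cdot(\rho S(\rho)\nabla U)-\rho^{-1}\nabla\rho\cdot\nabla U-(2S-\kappa)(\rho)|\nabla U|^2+\bar F .
\end{align*}
The mobility is thus $\rho S(\rho)$. It is strictly smaller than $\rho(1-\rho)$, since $\dv\dd^p\ne0$ for $p\ne0$.
\end{remark}

We carry out the following tasks.

T1) Approximating $\xi^p_r$ by local fluxes that are exactly divergence free, and proving that a solution exists for every $T$ (Theorem \ref{thex}).

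T2) Computing, for an arbitrary profile, the effect of a deviation on the cost of a typical agent (Proposition \ref{propvar}). The error is controlled by the distance between the profile and a rule that ignores the names and the histories of the agents.

T3) Showing, by backward induction over short time intervals, that this distance vanishes in equilibrium, so that every limit is a weak solution (Theorem \ref{thmain} (i)).

T4) Showing that every weak solution is such a limit (Theorem \ref{thmain} (ii)), and that feedbacks on one's own position do not suffice (Theorem \ref{thpos}).

\subsection{Plan of the paper}

Sections \ref{seccell} and \ref{secpde} deal with T1). Sections \ref{seclln} and \ref{seccol} prepare the estimates for the particle system, and Section \ref{sectag} completes T2). The main theorem is stated and proved in Section \ref{secmain}. Section \ref{secbib} discusses the literature.

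\subsection{Main notations}

Constants $C$ depend only on $d,K,T,\rho_0,F,G$, unless stated otherwise. Constants in $O(\cdot)$ may depend on all parameters except $L$. We put $K_1=2dK+dK^2$, so that $|\VC|\le K_1r(1-r)$ and $0\le\WC\le K_1$. For a family $Y=(Y_j)$ of random variables indexed by the agents,
\[
\nn{Y}^2=L^{-d}\sum_j\E|Y_j|^2 .
\]

\section{The cell problem}\label{seccell}

\begin{prop}\label{propcell}
For $r\in(0,1)$, $p\in\R^d$ and $\de>0$ there are a local function $f$ and a local flux $\zeta$ with $\dv\zeta\equiv0$ and $\|\dd^p+Df-\zeta\|_r\le\de$.
\end{prop}

\begin{proof}
Constants may depend on $r$ in this proof. Choose $f$ with $\|\dd^p+Df-\xi^p_r\|_r\le\de$ and put $v=\dv(\dd^p+Df)$. Then
\begin{equation}\label{Hm1}
|E_r[vg]|\le\de\|Dg\|_r\quad\text{for all local }g.
\end{equation}
It suffices to find a local flux $\sigma$ with $\dv\sigma=v$ and $\|\sigma\|_r\le C\de$, and to take $\zeta=\dd^p+Df-\sigma$.

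Let $B_n=\{|y|_\infty\le n\}$. Consider the states $(x,\eta)$ of $B_n$ with the tagged particle at $x$, and allow only moves inside $B_n$. Let $E^x$ be the Bernoulli expectation over the other sites, and put
\[
|\phi|^2=\sum_xE^x\phi^2,\qquad \EC(\phi)=\sum_x\EC_x,\qquad\EC_x=\tfrac12E^x\sum_m(D\phi)^2 .
\]

{\it Step 1.} Condition on the number $k\ge1$ of holes in $B_n$. We claim that a function of mean zero satisfies
\begin{equation}\label{poinc}
|\phi|^2\le C_kn^2\EC(\phi),
\end{equation}
where $C_k\le C$ if $k\ge(1-r)|B_n|/2$, and $C_k\le Cn^{2d+1}$ for all $k\ge1$.

The exchange $T_{yz}$ of the contents of two sites $y,z\ne x$ is a product of neighbour exchanges along a path of length at most $C|y-z|$ that avoids $x$, each bond being used at most twice. So $E^x(\phi\circ T_{yz}-\phi)^2$ is at most $C|y-z|$ times the terms of $\EC_x$ along this path. The spectral gap of the Bernoulli-Laplace model gives ${\rm Var}^x\phi\le C|B_n|^{-1}\sum_{y,z}E^x(\phi\circ T_{yz}-\phi)^2$, see \cite{Q} or \cite[Appendix 3]{KL}. Summing over the usual coordinate paths, with a bounded detour around $x$, we get ${\rm Var}^x\phi\le Cn^2\EC_x$.

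Next, $E^{x+e}\phi-E^x\phi$ is the $E^x$-mean of the increment of $\phi$ under the exchange of the contents of $x$ and $x+e$. List the sites $z\ne x$ by increasing distance from $x+e$. The probability $P_z$ that the $i$th site $z$ is the first hole is at most $(1-k/|B_n|)^{i-1}$. On this event, the exchange is obtained by applying $T_{x+e,z}$, then the move $e$, then $T_{x,z}$. (For $z=x+e$ the move $e$ suffices.) By the Cauchy-Schwarz inequality,
\[
|E^{x+e}\phi-E^x\phi|\le C\sum_z\big(P_z|z-x|\big)^{1/2}(\EC_x+\EC_{x+e})^{1/2}.
\]
The Poincar\'e inequality for the function $x\mapsto E^x\phi$ on $B_n$ now gives \eqref{poinc}.

{\it Step 2.} Let $w(x)=(1-2|x|_\infty/n)_+$, with $n$ large. Since $E_{r'}v=0$ for all $r'$, the function $w(x)v(\eta(x+\cdot))$ has mean zero for each $k$. It vanishes for $k=0$. Hence we can solve
\[
\dv D\phi=w(x)v(\eta(x+\cdot))
\]
with $\phi$ of mean zero for each $k$, and $\phi=0$ for $k=0$. The values $k<(1-r)|B_n|/2$ have exponentially small weight, and on them \eqref{poinc} bounds $\phi$ polynomially in $n$. Therefore $|\phi|^2\le Cn^2\EC(\phi)+o(1)$ as $n\to\infty$. Define
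\[
\sigma(\eta,m)=\Big(\sum_xw(x)\Big)^{-1}\sum_xD\phi\big((x,\eta(\cdot-x)),m\big),
\]
where the last sum is over those $x\in B_n$ for which the shifted move stays in $B_n$. This is a local flux with $\dv\sigma=v$ and $\|\sigma\|_r^2\le Cn^{-d}\EC(\phi)$.

{\it Step 3.} For $3n/4\le s<n$, let $\phi_s$ be the conditional expectation of $\phi(x,\cdot)$ given the configuration in $B_s$, and let $\tilde\phi$ be the average of the $\phi_s$. Let $\EC'$ be defined like $\EC$, but with all moves of $\Z^d$ and with $x\in B_{n/2+1}$ only. We claim that
\begin{equation}\label{cacc}
\EC'(\tilde\phi)\le C\EC(\phi)+Cn^{-2}|\phi|^2 .
\end{equation}
Moves inside $B_s$ commute with the conditioning, and moves outside $B_s$ do not affect $\phi_s$. Consider a bond $b=\{y,z\}$ with $y\in B_s$ and $z\notin B_s$, and write $D_b$ for the increment under the exchange across $b$. If $\phi^z_s$ is the conditional expectation given $B_s\cup\{z\}$, then
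\[
E^x(D_b\phi_s)^2\le2E^x(D_b\phi)^2+8E^x(\phi_s^z-\phi_s)^2 .
\]
The functions $\phi^z_s-\phi_s$ are projections of $\phi$ on mutually orthogonal subspaces, so their squared norms add up to at most $E^x\phi^2$. Each bond crosses the boundary of at most one $B_s$, and each $\phi_s$ has weight at most $C/n$ in $\tilde\phi$. This gives \eqref{cacc}.

{\it Step 4.} Put $g(\eta)=\sum_xw(x)\tilde\phi(x,\eta(\cdot-x))$. Then $\EC(\phi)=-E_r[vg]$. Moreover, $Dg$ is the sum over $x$ of the shifted gradients of $w\tilde\phi$. By \eqref{cacc} and Step 2,
\[
\|Dg\|_r^2\le Cn^d\big(\EC'(\tilde\phi)+n^{-2}|\phi|^2\big)\le Cn^d(\EC(\phi)+1).
\]
Now \eqref{Hm1} gives $\EC(\phi)\le C(\de^2n^d+1)$. Hence $\|\sigma\|_r\le C\de$ for large $n$.
\end{proof}

\begin{prop}\label{propfam}
Let $I\subset(0,1)$ be a compact interval and $\de\in(0,1)$. There are local functions $f^p_r$ and divergence free local fluxes $\zeta^p_r$, linear in $p$, smooth in $r\in I$ and lying in fixed finite-dimensional spaces, such that
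\[
\|\dd^p+Df_r^p-\zeta^p_r\|_r\le\de|p|,\qquad\|\xi^p_r-\zeta^p_r\|_r\le\de|p|,\qquad\mm_r(\zeta^p_r)=S(r)p .
\]
Consequently $\VC$ and $\WC$ are continuous. They are Lipschitz in $p$, uniformly in $r$.
\end{prop}

\begin{proof}
For fixed local $f$ and $\zeta$, the quantity $\|\dd^p+Df-\zeta\|^2_r$ is a polynomial in $r$. Proposition \ref{propcell}, applied to the basis vectors, and a partition of unity on $I$ give the first bound with any prescribed accuracy. The second bound follows from the first, because $\dd^p+Df-\xi_r^p$ is a limit of gradients and $\xi_r^p-\zeta$ is orthogonal to gradients.

Then $\mm_r(\zeta^p_r)=\tilde S(r)p$ for a smooth matrix $\tilde S$ close to $S$. Replacing $p$ by $S(r)\tilde S(r)^{-1}p$ in $\zeta^p_r$ gives the identity, and changes the flux arbitrarily little if the initial accuracy is high enough. Finally, $\hat a$ is bounded and Lipschitz, and $\|\xi^p_r\|_r\le|p|$. So $\VC$ and $\WC$ are Lipschitz in $p$, and they are locally uniform limits of continuous functions.
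\end{proof}

\begin{prop}\label{propnc}
If $p\ne0$, there are no constants $a_e$ such that $\xi^p_r(\eta,e)=a_e(1-\eta(e))$ a.s. for all $e$.
\end{prop}

\begin{proof}
Suppose there are such constants. Then $a_{-e}=-a_e$. Let $\xi'$ and $D'$ be the restrictions of $\xi^p_r$ and $D$ to the moves $(y,z)$. Orthogonality to gradients gives
\begin{equation}\label{nc}
\langle\xi',D'g\rangle_r=-E_r\Big[g\sum_ea_e(\eta(e)-r)\Big].
\end{equation}
Expand functions in the products of the variables $\eta(y)-r$. Components of different degrees have orthogonal $D'$-gradients, and \eqref{nc} vanishes in degrees greater than one. As $\xi'$ is a limit of $D'$-gradients, it is a limit of gradients of linear functions. So on possible moves $\xi'(\eta,(y,z))=u(y,z)$, with $u$ deterministic and square summable.

If $y,z\notin\{0,e\}$, then the move $(y,z)$ followed by $e$ has the same result as $e$ followed by $(y-e,z-e)$. The fluxes $\dd^p+Df$, and hence $\xi^p_r$, have equal sums along these two paths. Thus $u(y,z)=u(y-e,z-e)$. Every bond not containing $0$ can be translated to infinity without meeting $0$, so $u=0$. By \eqref{nc}, all $a_e$ vanish. This contradicts $\mm_r(\xi_r^p)=S(r)p\ne0$.
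\end{proof}

\section{Cauchy problem for the forward-backward system}\label{secpde}

\begin{lemma}\label{lempde}
Let $v$ and $W$ be measurable on $Q$ and bounded by $K_1$. Equation \eqref{fw} with $V=\rho(1-\rho)v$ has a unique solution with values in $[0,1]$, and \eqref{bw} then has a unique solution in $W^{2,1}_q$. There are $r_0,\beta>0$ and $C$, independent of $v$ and $W$, such that
\[
r_0\le\rho\le1-r_0,\qquad\|\rho\|_{C^\beta}+\|\nabla\rho\|_{L^q}+\|U\|_{W^{2,1}_q}+\|\nabla U\|_{C^\beta}\le C .
\]
\end{lemma}

\begin{proof}
Replace $\rho(1-\rho)$ by its positive part. Duhamel's formula and the contraction principle give a unique bounded solution, with a H\"older bound. The parabolic Calder\'on-Zygmund inequality bounds $\nabla\rho$ in $L^q$. Both $\rho$ and $1-\rho$ solve Fokker-Planck equations with bounded drifts and positive initial data. Aronson's Gaussian lower bound \cite{Ar} therefore gives $r_0$.

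After division by $\rho$, equation \eqref{bw} reads $\pa_tU+S(\rho)\Delta U+b\cdot\nabla U=-W/\rho-\bar F$, where
\[
b=\big(S'(\rho)+(S(\rho)-1)/\rho\big)\nabla\rho+V/\rho .
\]
The leading coefficient is H\"older continuous and bounded below, and $b$ is bounded in $L^q$ with $q>d+2$. The $W^{2,1}_q$ theory \cite[Theorem IV.9.1]{LSU} and the Sobolev embedding complete the proof.
\end{proof}

\begin{theorem}\label{thex}
(i) A solution exists for every $T$.

(ii) If $(\rho,p)$ is a weak solution and $\rho$ is deterministic, then $p=\nabla U$ and $(\rho,U)$ is a deterministic solution.
\end{theorem}

\begin{proof}
(i) For continuous $v,W$ bounded by $K_1$, take $(\rho,U)$ from Lemma \ref{lempde}, and map $(v,W)$ to
\[
\big(\VC(\rho,\nabla U)/(\rho(1-\rho)),\ \WC(\rho,\nabla U)\big).
\]
This pair is again bounded by $K_1$. The range of the map is relatively compact in the uniform norm, by the H\"older bounds and Proposition \ref{propfam}. If $(v,W)$ converge uniformly, then $\rho$ converges uniformly and $\nabla\rho$ converges in $L^q$. Then $\nabla U$ converges uniformly, by compactness and uniqueness for \eqref{bw}. So the map is continuous, and Schauder's theorem applies.

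(ii) Let $(p',U')$ be an independent copy of $(p,U)$. The difference $U-U'$ solves a linear equation as above, with zero terminal data and a source bounded by $C|p-p'|$. Hence
\[
\|\nabla(U-U')(t)\|_\infty^q\le C\int_t^T\|p(s)-p'(s)\|_\infty^q\,ds .
\]
By \eqref{cons}, $p(t)-p'(t)$ is a conditional expectation of $\nabla(U-U')(t)$. Taking expectations and using Gronwall's lemma, we get $p=p'$. So $p$ and $U$ are deterministic.
\end{proof}

\section{Dynamic law of large numbers}\label{seclln}

In Sections \ref{seclln}--\ref{sectag} the profiles are arbitrary. Let $P^0$ be the law of the process $\om$ with zero efforts and uniform initial distribution, which is reversible. The relative entropy of the law of $\om$ satisfies
\begin{equation}\label{ent}
H({\rm Law}(\om)\,|\,P^0)\le CL^d .
\end{equation}
Indeed, by exchangeability the initial law contributes at most $L^d\log2$. By Girsanov's formula, each pair $(j,e)$ contributes at most $K^2T$.

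We shall need coefficients that are random but have few possible values. A uniformly bounded sequence of random fields $b^L$ on $Q$ is {\it tame} if, for every $\lambda>0$, there are a finite set of deterministic continuous fields and random elements $\hat b^L$ of this set with
\[
\limsup_L\E\int_0^T\sup_x|b^L-\hat b^L|\,dt\le\lambda .
\]
No adaptedness is required. Continuous functions of tame fields are tame, and tame fields are tight in $L^2(Q)$. By the Arzel\`a-Ascoli theorem, a bounded sequence that is equicontinuous in $x$ is tame if its law does not depend on $L$, or if
\begin{equation}\label{tame}
\lim_{\tau\to0}\limsup_L\E\int_Q|b^L(t,x)-b^L(\tau\lfloor t/\tau\rfloor,x)|\,dx\,dt=0 .
\end{equation}
A {\it tame local function} $g(t,x,\eta)$ depends on a fixed finite set of sites and is tame for each configuration of these sites.

\begin{lemma}\label{lemlln}
(i) The sequence $\Xi^L$ is tight. Every limit $\Xi=(\rho,V,W)$ satisfies \eqref{fw}, with $|V|\le K_1\rho(1-\rho)$ and $0\le W\le K_1$.

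(ii) Suppose that $\Xi^L\to\Xi$ in probability. For a tame local function $g$,
\begin{equation}\label{loceq}
\E\Big|L^{-d}\int_0^T\sum_jg(t,X_j,\eta^j)\,dt-\int_Q\rho\,E_\rho g\Big|\to0 .
\end{equation}
For tame $b^L$, the integrals of $b^L$ against $V^L-V$ and $W^L-W$ tend to zero in the mean.

(iii) If $\al_{j,e}=a_e(t,X_j,\eta^j)$ with deterministic tame local functions $a_e$, then $\Xi^L$ converges to the unique deterministic $\Xi$ satisfying \eqref{fw} with $V=\rho E_\rho\sum_ea_ee$ and $W=\frac12\rho E_\rho|a|^2$.
\end{lemma}

\begin{proof}
For smooth $\varphi$, Dynkin's formula gives
\[
(\varphi,\mu^L_t)=(\varphi,\mu^L_0)+\int_0^t(\Delta\varphi,\mu_s^L)\,ds+\int_{[0,t]\times\T^d}\nabla\varphi\cdot dV^L+O(1/L),
\]
up to a martingale of variance $O(L^{-d})$. This yields tightness, continuity in time of the limit, and \eqref{fw} with $0\le\rho\le1$.

We use the superexponential estimate of \cite{KOV}, \cite[Chapter 10, Theorem 3.1]{KL}. Let $g$ be local and $\varphi$ continuous on $Q$. Let $\tilde g(r)$ be the Bernoulli mean of $g$, and $\eta^{\ve L}(x)$ the density in the box of radius $\ve L$ around $x$. Then the probability, for the symmetric process started from Bernoulli$(1/2)$, that
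\[
\Big|L^{-d}\int_0^T\sum_x\varphi(t,x/L)\{g(\eta_t(x+\cdot))-\tilde g(\eta_t^{\ve L}(x))\}\,dt\Big|>\lambda
\]
has a logarithm which, divided by $L^d$, tends to $-\infty$ as $L\to\infty$ and then $\ve\to0$, for every $\lambda>0$. The same holds under $P^0$, whose unlabelled density with respect to that process is at most $2^{L^d}$. By \eqref{ent} and the entropy inequality, the probability of this event tends to zero under our profiles.

This proves (ii) for deterministic continuous coefficients, and hence for tame ones. The bound on $V$ follows from $|\al_{j,e}|\le K(1-\eta^j(e))$ and \eqref{loceq}. In (iii), $V$ is a polynomial in $\rho$ with bounded coefficients, so \eqref{fw} has a unique bounded solution by Duhamel's formula.
\end{proof}

From now on we work along a subsequence on which $\Xi^L$ converges in law. By Skorokhod's theorem, we can add to each probability space a copy of $\Xi$ so that $\Xi^L\to\Xi$ in probability. The filtrations are not enlarged. Let $U$ be the pathwise solution of \eqref{bw} for $\Xi$. Define the predictable {\it forecasts}
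\[
\rho^L(t,\cdot)=\E[\rho(t,\cdot)\,|\,\FC^L_{t-}],\qquad p^L(t,\cdot)=\E[\nabla U(t,\cdot)\,|\,\FC^L_{t-}] .
\]

\begin{lemma}\label{lemfore}
The fields $\rho^L$ and $p^L$ are tame, and $\E\int_0^T\|\rho^L-\rho\|_\infty dt\to0$.
\end{lemma}

\begin{proof}
Both fields inherit the H\"older bounds in $x$ from Lemma \ref{lempde}. Since $\mu^L_t$ is adapted and converges to $\rho(t)$, the difference $\rho^L(t)-\rho(t)$ tends to zero weakly, and hence uniformly. Put $t_k=k\tau$. For $t_k\le t\le t_{k+1}$, orthogonality of martingale increments and the H\"older continuity of $\nabla U$ give, for each $x$,
\[
\E|p^L(t)-p^L(t_k)|^2\le\E|p^L(t_{k+1})|^2-\E|p^L(t_k)|^2+C\tau^\beta .
\]
The sum over $k$ telescopes, which proves \eqref{tame}.
\end{proof}

A {\it configuration flux} is a function $\Theta_t(\om,\om')$ of the possible transitions, antisymmetric in $(\om,\om')$. Put $\dv\Theta(\om)=\sum_{\om'}\Theta(\om,\om')$ and
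\[
A[\Theta]=\frac1L\sum_{\text{jump times }t}\Theta_t(\om(t-),\om(t)).
\]
If $\Theta$ is deterministic, the compensator of $A[\Theta]$ is
\begin{equation}\label{comp}
\int\Big(L\dv\Theta+\sum_{\om'}\al(\om')\Theta(\om(t),\om')\Big)dt,
\end{equation}
where $\al(\om')$ is the effort attached to the transition to $\om'$. The next bound allows $\Theta$ to depend on the future.

\begin{lemma}\label{lemflux}
Let $\Theta$ be bounded uniformly in $L$ and determined by a discrete random variable of Shannon entropy at most $C_0L^d+O(1)$. Then, with $C$ depending also on $C_0$,
\[
\limsup_LL^{-d}\,\E\Big(|A[\Theta]|+\Big|\int L\dv\Theta\,dt\Big|\Big)\le C\limsup_L\Big(L^{-d}\,\E\int\sum_{\om'}\Theta^2dt\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
First let $\Theta$ be deterministic. Then
\[
E^0\exp\Big\{A[\Theta]-\int L^2\sum_{\om'}(\cosh(\Theta/L)-1)\,dt\Big\}\le1 .
\]
Indeed, the Feynman-Kac operator has off-diagonal entries $L^2e^{\Theta/L}$ and diagonal entries $-L^2\sum\cosh(\Theta/L)$. By antisymmetry, its symmetric part is the generator with rates $L^2\cosh(\Theta/L)$, which is nonpositive in $L^2$ of the uniform measure. Also, the exponential martingale gives
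\[
E^0\exp\Big\{A[\Theta]-\int L\dv\Theta\,dt-\int L^2\sum_{\om'}(e^{\Theta/L}-1-\Theta/L)\,dt\Big\}=1 .
\]
For large $L$, the last integral in each exponent is at most $\int\sum\Theta^2dt$.

Now let $\mathfrak d$ be the discrete variable, together with the sign of the quantity to be estimated. By \eqref{ent}, the law of $(\mathfrak d,\om)$ has entropy at most $CL^d$ relative to ${\rm Law}(\mathfrak d)\otimes P^0$. Apply the entropy inequality with the flux $\pm\lambda\Theta$. For $Y=A[\Theta]$ and for $Y=A[\Theta]-\int L\dv\Theta\,dt$, we obtain
\[
\lambda\,\E|Y|\le CL^d+\lambda^2\,\E\int\sum_{\om'}\Theta^2dt .
\]
Let $L\to\infty$ and optimize over $\lambda>0$.
\end{proof}

\section{Mixing of labels}\label{seccol}

We shall test the agents against {\it colours}. These are random integers $c_j$ with $|c_j|\le n$ and $\nn c\le2$, where $n$ does not depend on $L$. They are constant in time and may depend on the whole trajectory. The entropy of $c_j$ is at most $C+\E|c_j|$, so the entropy of $c$ is at most $CL^d$, with $C$ independent of $n$.

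Let $k_\ve=\ve^{-d}k(\cdot/\ve)$, where $k$ is a smooth probability density supported in the unit ball. Let $\chi$ be smooth, with $\chi(r)\ge\max(r,r_0/2)$, and $\chi(r)=r$ for $r\ge r_0$. The local mean colour is
\[
\ga=\ga[c]=\frac{\mu_\ve[c]}{\chi(\mu_\ve[1])},\qquad\text{where}\quad\mu_\ve[c](x)=L^{-d}\sum_ic_ik_\ve(x-X_i).
\]
It is smooth in $x$, and it changes by $O(L^{-d-1})$ at each jump. Moreover $|\ga|\le n$ and $\ga^2\le\ga[c^2]$, and
\begin{equation}\label{gam2}
\int\ga[c^2]\,dx+L^{-d}\sum_j\ga[c^2](X_j)\le CL^{-d}\sum_jc_j^2\qquad\text{for large }L.
\end{equation}

For fixed $\ve$, the fields $\ga$, $\nabla\ga$ and $\ga[c^2]$ are tame. Indeed, the increment of $\mu_\ve[c](x)$, or of one of its derivatives, over $[t,t']$ equals $L^{-d}A[\Theta]$ for a bounded flux supported on $[t,t']$. By Lemma \ref{lemflux}, the $\limsup$ of its mean modulus is $O(\sqrt{t'-t})$, and \eqref{tame} follows.

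Below, $o(1)$ denotes a quantity that vanishes when first $L\to\infty$ and then $\ve\to0$.

A {\it family} is a field $\sigma(t,x)$ of local fluxes, smooth on $Q$ and chosen at random from a finite set independent of $L$. Its {\it lift} to agent $j$ is the configuration flux
\[
\sigma_j(\om,\om')=\sigma\big(t,\tfrac12(X_j+X_j')\big)(\eta^j,m),
\]
where $m$ is the transition as seen from $j$. We write $\bar\ga_j=\frac12(\ga(\om,X_j)+\ga(\om',X_j'))$.

\begin{prop}\label{propcol}
(i) For every tame local function $g$ not depending on $\ve$,
\[
L^{-d}\,\E\Big|\int_0^T\sum_j(c_j-\ga(X_j))\,g(t,X_j,\eta^j)\,dt\Big|=o(1).
\]

(ii) If a family satisfies $\|\sigma(t,x)\|_{\rho(t,x)}\le b$ a.s. on $Q$, for a constant $b$, then
\[
L^{-d}\,\E\int_s^{s'}\sum_{\om'}\Big(\sum_j(c_j-\bar\ga_j)\sigma_j\Big)^2dt\le Cb^2(s'-s)+o(1).
\]
\end{prop}

\begin{proof}
(i) We may assume that $g$ is chosen from a finite set of continuous functions. Let $c(x)$ be the colour at an occupied site $x$. Since $\rho\ge r_0$, we have $\chi(\mu_\ve[1])-\mu_\ve[1]\to0$ as $L\to\infty$. So the sum over $j$ may be replaced by
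\[
\sum_{x,x'}L^{-d}k_\ve\Big(\frac{x-x'}L\Big)Y_{xx'},\qquad Y_{xx'}=\eta(x)\eta(x')(c(x)-c(x'))\frac{g(t,x/L,\eta(x+\cdot))}{\chi(\mu_\ve[1](x/L))}.
\]
We multiply $Y_{xx'}$ by the indicator that there are at least two holes within distance $R$ of $x$. By \eqref{loceq} and $\rho\le1-r_0$, the resulting error vanishes as $R\to\infty$, uniformly in $\ve$. The function $Y_{xx'}$ is bounded uniformly in $\ve$. It changes sign under the exchange $\om\mapsto\om^{xx'}$ of the agents at $x$ and $x'$.

This exchange can be realized by possible transitions. Mark the first two holes near $x$, in a fixed order. By Wilson's theorem on sliding puzzles \cite{Wi}, one hole can produce every arrangement of the right parity in a box with sides of length at least three. Two interchangeable holes can therefore produce every arrangement. Using such rearrangements, first gather the two holes next to the agent from $x$. Then carry the three of them through successive boxes of bounded size, along a coordinate path, until $x'$ is within bounded distance. Exchange the two agents inside one more box, and undo all the earlier steps in reverse order. (If $x'$ is within distance $R+C$ of $x$, a single box suffices.)

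The outcome is $\om^{xx'}$. Each step exchanges a marked hole with a neighbouring site, so it is either a possible transition or does nothing. The sequence of bonds depends only on $x$, $x'$ and the sites of the marked holes. Each bond is used at most $C_R$ times and lies within distance $R+C$ of the coordinate path.

For all $x,x'$ and $\om$, send the flow $\frac12L^{-d}k_\ve((x-x')/L)Y_{xx'}(\om)$ along this path from $\om$ to $\om^{xx'}$. Call the superposition $L\Theta$. By the antisymmetry of $Y_{xx'}$, the sum to be estimated equals $L\dv\Theta$.

A given bond is used by at most $C_R(\ve L)^{d+1}$ pairs $(x,x')$ with $|x-x'|\le\ve L$. The starting configuration is determined by the transition, the pair, the marked holes and the step. As $L^{-d}k_\ve\le C(\ve L)^{-d}$, we get $|\Theta|\le C'\ve$, with $C'$ depending on $R$, $n$ and $g$ only. Lemma \ref{lemflux} bounds the $\limsup$ in (i) by $C''\ve$, plus the error due to $R$. Let $\ve\to0$ and then $R\to\infty$.

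(ii) Expand the square. Only pairs of agents at bounded distance contribute. Up to $O(L^{d-1})$, the off-diagonal terms are a finite sum, over $y\ne0$, of expressions
\[
\sum_j(c_j-\ga(X_j))\,\eta^j(y)\,(c(x_j+y)-\ga(X_j))\,g_y(t,X_j,\eta^j).
\]
The proof of (i) applies to them. Indeed, the additional bounded factor changes by $O(L^{-d})$ under the exchange $\om\mapsto\om^{xx'}$, unless $x'=x+y$. These exceptional $x'$ are negligible, and otherwise we may symmetrize the factor.

Up to $O(L^{d-1})$, the diagonal terms are at most $2\sum_j(c_j^2+\ga[c^2](X_j))\,g(t,X_j,\eta^j)$, where $g=\sum_m\sigma^2$. Statement (i) holds for $c^2$ as well, with the same proof. So we may replace $c_j^2$ by $\ga[c^2](X_j)$. Since $E_\rho g\le2b^2$, the claim follows from \eqref{loceq}, \eqref{gam2} and $\nn c\le2$.
\end{proof}

\section{Tagged agents and their deviations}\label{sectag}

Fix $\de\in(0,1)$, and apply Proposition \ref{propfam} on $I=[r_0/2,1-r_0/2]$. Define the {\it reference efforts} $\bar a$ and their distance $h$ from the given profile by
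\begin{gather*}
z_{j,e}=\zeta^{\,p^L(t,X_j)}_{\rho^L(t,X_j)}(\eta^j,e),\qquad\bar a_{j,e}=\hat a(z_{j,e}),\\
h(s)=\limsup_L\Big(\int_s^T\nn{\al-\bar a}^2dt\Big)^{1/2}.
\end{gather*}
With positions taken at $t-$, the reference efforts are predictable. By Lemma \ref{lemfore}, they are tame local functions of $(t,X_j,\eta^j)$.

The pair $(U,\rho)$ is a bounded random element of the separable space $W^{2,1}_q\times(C(Q)\cap L^q_tW_x^{1,q})$. So for $\de'>0$ there is a smooth pair $(\psi,\varrho)$ with the following properties. It is a function of $\Xi$ with finitely many values, and $\varrho$ takes values in $I$. It is within $\de'$ of $(U,\rho)$ outside an event of probability at most $\de'$, and $\psi=0$ on that event. Introduce
\[
Z=\zeta_\varrho^{\nabla\psi},\qquad\Phi=f_\varrho^{\nabla\psi},\qquad\DC=\dd^{\nabla\psi},\qquad\sigma=\DC+D\Phi-Z,
\]
and the residual
\[
\RC=\rho\,\pa_t\psi+\nabla\cdot(\rho\,\mm_\rho(Z))+(V-\nabla\rho)\cdot\nabla\psi+W+\rho\bar F .
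\]
The vector $\mm_r(\zeta^p_{r'})$ is smooth in $(r,r')$, linear in $p$, and equal to $S(r)p$ for $r'=r$. By \eqref{bw}, we can therefore fix $\de'$ so small that
\begin{gather}
\|Z\|_\rho\le C,\qquad\|\sigma\|_\rho\le C\de\qquad\text{a.s. on }Q,\label{P1}\\
\E\sup|\psi-U|^2+\E\sup|Z-\zeta_\rho^{\nabla U}|^2+\E\int_Q\RC^2\le\de^2 .\label{P2}
\end{gather}

Fix $0\le s\le s'\le T$. In this section, time integrals and the functionals $A$ are taken over $(s,T]$. For each value of $(\psi,\varrho)$, the running sum $A[Z_j]$ minus its compensator \eqref{comp} is a martingale. Let $M_j$ be its terminal value, with the random pair $(\psi,\varrho)$ substituted. Let $\Gamma_j$ be the cost paid by $j$ after time $s$, including the terminal cost, and put
\[
R_j=\Gamma_j-\psi(s,X_j(s))-M_j .
\]

\begin{prop}\label{proptag}
With $C$ independent of $\de$,
\[
\limsup_L\nn R\le C\big(\de+\sqrt{s'-s}\,h(s)+h(s')\big).
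\]
\end{prop}

\begin{proof}
The fourth moments of the $R_j$ are bounded uniformly in $j$ and $L$. Suppose $\nn R\ge\de$. Let $c_j$ be the integer nearest to $R_j/\nn R$, or zero if that integer exceeds $n$ in modulus. For $n$ large and independent of $L$, we have $\nn c\le2$ and $L^{-d}\E\sum c_jR_j\ge\nn R/4$. So it suffices to bound $L^{-d}\E\sum c_jR_j$ for arbitrary colours. We write $Y\approx Y'$ if $L^{-d}\E|Y-Y'|\le C\de+o(1)$.

{\it Step 1.} At a jump of $j$, the increment of $\psi(t,X_j)$ is $\DC_j/L+O(L^{-3})$. Also $G(\cdot,\mu^L_T)\to U(T)$ uniformly. By \eqref{P2},
\begin{equation}\label{st1}
\sum_jc_jR_j\approx\sum_jc_j(A[\DC_j]-M_j)+\int\sum_jc_j\big(\pa_t\psi+F+\tfrac12|\al_j|^2\big)dt .
\end{equation}

{\it Step 2.} We claim that
\begin{equation}\label{st2}
A\Big[\sum_j(c_j-\bar\ga_j)(\DC_j-Z_j)\Big]\approx0 .
\end{equation}
We have $\DC-Z=\sigma-D\Phi$. The part with $\sigma$ is $\approx0$, by Lemma \ref{lemflux}, Proposition \ref{propcol} (ii) and \eqref{P1}. For the other part, put $\Psi=\sum_j(c_j-\ga(X_j))\Phi(t,X_j)(\eta^j)$. By the product rule,
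\[
\Psi(\om')-\Psi(\om)=\sum_j(c_j-\bar\ga_j)(D\Phi)_j+\Theta,
\]
where $\Theta$ is antisymmetric and $O(1/L)$. Lemma \ref{lemflux} gives $A[\Theta]\approx0$. The functional $A$ of the left side telescopes to $L^{-1}(\Psi(T)-\Psi(s)-\int\pa_t\Psi\,dt)=O(L^{d-1})$. This proves \eqref{st2}, that is,
\[
\sum_jc_jA[\DC_j]\approx\sum_jc_jA[Z_j]-A\Big[\sum_j\bar\ga_jZ_j\Big]+A\Big[\sum_j\bar\ga_j\DC_j\Big].
\]

{\it Step 3.} The last two functionals may be replaced by the expressions \eqref{comp}. Indeed, $\ga$ is linear in $c$. For each value of $(\psi,\varrho)$, the coefficient of $c_i$ in either flux is a deterministic flux of size $O(L^{-d})$. Its martingale has variance $O(L^{-d})$, so the total error is $O(L^{d/2})$ in the mean.

Put $\Upsilon=\frac12\sum_ee\cdot\nabla_xZ(\eta,e)$. Since $Z(t,x)$ is divergence free for each $(t,x)$, Taylor's formula at the midpoints gives
\begin{align*}
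L\dv Z_j&=\Upsilon(t,X_j,\eta^j)+O(1/L),\\
L\dv\sum_j\bar\ga_jZ_j&=\sum_j\Big(\ga\Upsilon+\tfrac12\nabla\ga\cdot\sum_eZ(\eta^j,e)e\Big)+O(L^{d-1}),\\
L\dv\sum_j\bar\ga_j\DC_j&=\sum_j\nabla\cdot(\ga\nabla\psi)(X_j)+O(L^{d-1}).
\end{align*}
In the last line, the terms containing $\eta(x)\eta(x+e)$ cancel in pairs. Substituting into \eqref{st1}, we get
\begin{equation}\label{st3}
\begin{split}
\sum_jc_jR_j\approx{}&\int\sum_j\Big\{(c_j-\ga)\Upsilon-\tfrac12\nabla\ga\cdot\sum_eZ(\eta^j,e)e+\nabla\cdot(\ga\nabla\psi)+c_j(\pa_t\psi+F)\Big\}dt\\
&+L^d\int\ga\nabla\psi\cdot dV^L+L^d\int\ga\,dW^L+\TC(\al),
\end{split}
\end{equation}
where
\[
\TC(\al)=\int\Big\{\tfrac12\sum_j(c_j-\ga(X_j))|\al_j|^2+\sum_{\om'}\al(\om')\sum_j(c_j-\bar\ga_j)Z_j\Big\}dt .
\]

{\it Step 4.} By Proposition \ref{propcol} (i), we may replace $c_j$ by $\ga(X_j)$ in the first line of \eqref{st3}. By Lemma \ref{lemlln} (ii), all terms other than $\TC(\al)$ then add up, in the sense of $\approx$, to
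\[
L^d\iint\big\{-\rho\nabla\ga\cdot\mm_\rho(Z)+\rho\nabla\cdot(\ga\nabla\psi)+\ga(\rho\,\pa_t\psi+\rho\bar F+V\cdot\nabla\psi+W)\big\}=L^d\iint\ga\RC .
\]
Here we integrated by parts in $x$. By \eqref{gam2} and \eqref{P2}, this is $\approx0$.

{\it Step 5.} The reference efforts of the agents near $j$ are, up to an error $o(1)$, tame local functions of $(t,X_j,\eta^j)$. So $\TC(\bar a)\approx0$ by Proposition \ref{propcol} (i). To estimate $\TC(\al)-\TC(\bar a)$, use the Cauchy-Schwarz inequality separately on $(s,s']$ and on $(s',T]$. Bound the first sum in $\TC$ by \eqref{gam2}, and the second by Proposition \ref{propcol} (ii) and \eqref{P1}. This gives
\[
L^{-d}\,\E|\TC(\al)-\TC(\bar a)|\le C\sqrt{s'-s}\,h(s)+Ch(s')+o(1),
\]
and completes the proof.
\end{proof}

The term $\TC$ contains all the pushes that agents exert on each other. Step 5 shows that they have no net effect when the efforts do not distinguish between labels.

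Put $\ell(a,z)=\frac12|a|^2+a\cdot z$. The next result gives the average effect of unilateral deviations.

\begin{prop}\label{propvar}
For each $j$, let $\al_j'$ be a deviation that agrees with $\al_j$ on $[0,s]$. Then
\[
L^{-d}\sum_j(J_j(\al_j')-J_j)=L^{-d}\sum_j\E\int\La_j\big(\ell(\al_j',z_j)-\ell(\al_j,z_j)\big)dt+\mathfrak e,
\]
where $|\mathfrak e|\le\nn{\La(T)-1}\,\nn R+C\de+o(1)$.
\end{prop}

\begin{proof}
By \eqref{Lam}, every moment of $\La_j$ is bounded uniformly in $j$ and $L$. Since $\La_j=1$ on $[0,s]$,
\[
J_j(\al'_j)-J_j=\E\int\tfrac12\La_j(|\al_j'|^2-|\al_j|^2)\,dt+\E\big[(\La_j(T)-1)(\psi(s,X_j(s))+M_j+R_j)\big].
\]
The terms with $R_j$ are bounded by the Cauchy-Schwarz inequality.

For the other terms, first fix one of the finitely many values of $(\psi,\varrho)$. Consider the martingale
\[
\sum_j\Big\{(\La_j(t)-1)\big(\psi(s,X_j(s))+M_j(t)\big)-\langle\La_j,M_j\rangle_t\Big\}.
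\]
Each transition affects a bounded number of the terms, and changes the $j$th one by $O(1/L)(1+\La_j)(1+|M_j|)$. So the variance of this martingale is $O(L^d)$. After division by $L^d$ it tends to zero in $L^2$. Hence it remains negligible when we substitute the random value of $(\psi,\varrho)$.

By \eqref{Lam}, the bracket is
\[
\langle\La_j,M_j\rangle_T=\int\La_j\sum_e(\al'_{j,e}-\al_{j,e})\big(Z(t,X_j)(\eta^j,e)+O(1/L)\big)dt .
\]
By \eqref{P2} and Lemma \ref{lemfore}, we may replace $Z$ by $\zeta_{\rho^L}^{\nabla U}$, with an averaged error at most $C\de+o(1)$. The integrand is then linear in $\nabla U(t,\cdot)$, and all its other ingredients are adapted. Conditioning on $\FC^L_{t-}$ replaces $\nabla U$ by $p^L$, and so produces $z_{j,e}$.
\end{proof}

\section{Mean field limit as an $\epsilon$-equilibrium}\label{secmain}

For an integer $k\ge1$, define the local rule
\[
a^k_e(r,p,\eta)=E_r\big[\hat a(\xi^p_r(\cdot,e))\,\big|\,\eta(y),\ |y|\le k\big].
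\]
It takes values in $[-K,K]$ and vanishes if $\eta(e)=1$. By Proposition \ref{propfam}, it is continuous in $(r,p)$, and $E_r|a^k_e-\hat a(\xi^p_r(\cdot,e))|^2\to0$ as $k\to\infty$, locally uniformly in $(r,p)$. It also carries exactly the right current: $rE_r\sum_ea^k_ee=\VC(r,p)$.

We can now prove the main result.

\begin{theorem}\label{thmain}
Let $d\ge2$, let $T$ and $K$ be arbitrary, and let $F,G,\rho_0$ be as in Section 1.2.

(i) For every asymptotically Nash sequence of profiles, $\Xi^L$ is tight. Each limit point is the law of $(\rho,\VC(\rho,p),\WC(\rho,p))$ for some weak solution $(\rho,p)$.

(ii) Conversely, let $(\rho,p)$ be a weak solution, used as a public signal independent of the initial positions and of the jump clocks. There are $k_L\to\infty$ such that the profiles
\begin{equation}\label{strat}
\al_{j,e}=a_e^{k_L}\big(\rho(t,X_j),p(t,X_j),\eta^j\big)
\end{equation}
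are asymptotically Nash, and $\Xi^L\to(\rho,\VC(\rho,p),\WC(\rho,p))$ in probability.

(iii) A deterministic density $\rho$ is the limit of $\mu^L$ along an asymptotically Nash sequence if and only if $(\rho,U)$ is a solution for some $U$. Such densities exist, and they are attained without a public signal.
\end{theorem}

\begin{proof}
(i) Take a convergent subsequence as in Section \ref{seclln}, and fix $\de$. We first show that
\begin{equation}\label{h0}
h(0)\le C\sqrt\de .
\end{equation}
Let $s<s'$. Let agent $j$ use $\bar a_j$ on $(s,\tau_j]$ and $\al_j$ at all other times. Here $\tau_j$ is the first time at which $\La_j\notin(1/2,2)$, or $s'$ if that comes earlier. Put
\[
b^2=L^{-d}\sum_j\E\int_s^{\tau_j}|\al_j-\bar a_j|^2dt .
\]
By \eqref{Lam}, $\nn{\La(T)-1}^2\le8b^2$. By strong convexity, $\ell(\al_j,z_j)-\ell(\bar a_j,z_j)\ge\frac12|\al_j-\bar a_j|^2$. The Nash property and Proposition \ref{propvar} give
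\[
\tfrac14b^2\le\epsilon_L+\sqrt8\,b\,\nn R+C\de+o(1).
\]
Hence $b\le C\nn R+C\sqrt\de+o(1)$.

On $\{\tau_j<s'\}$ we have $|\La_j(T)-1|\ge1/2$. Since the efforts are bounded, Chebyshev's inequality gives $\int_s^{s'}\nn{\al-\bar a}^2dt\le Cb^2$. By Proposition \ref{proptag},
\[
h(s)\le C\big(\sqrt\de+\sqrt{s'-s}\,h(s)+h(s')\big).
\]
If $s'-s\le1/(4C^2)$, this yields $h(s)\le2C(\sqrt\de+h(s'))$. The admissible length of the interval does not depend on $\de$, and $h(T)=0$. Finitely many steps of backward induction prove \eqref{h0}.

Let $\varphi$ be continuous on $Q$. In $\int\varphi\,dV^L$ and $\int\varphi\,dW^L$, replace $\al$ by $\bar a$, using \eqref{h0}. Then apply \eqref{loceq}, Lemma \ref{lemfore} and Proposition \ref{propfam}. The fields $V$, $W$ and $p^L$ do not depend on $\de$, so letting $\de\to0$ gives
\[
\E\Big|\int_Q\varphi\,(V-\VC(\rho,p^L))\Big|+\E\Big|\int_Q\varphi\,(W-\WC(\rho,p^L))\Big|\to0 .
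\]
By Lemma \ref{lemfore}, along a further subsequence $(\Xi,U,\rho^L,p^L)$ converges in law to some $(\Xi,U,\rho,p)$, with the last two components in $L^2(Q)$. In the limit, $V=\VC(\rho,p)$ and $W=\WC(\rho,p)$.

It remains to check \eqref{cons}. Let $H$ be a bounded continuous function of the restrictions of two fields to $[0,s]\times\T^d$. By the definition of $p^L$,
\[
\E\Big[H(\rho^L,p^L)\int_s^T\!\!\int\varphi\,(\nabla U-p^L)\Big]=0,
\]
and this identity passes to the limit. So for a.e. $t$ we have $\E[\nabla U(t)-p(t)\,|\,\GC_s]=0$ for all rational $s<t$. As $s\uparrow t$, the $\sigma$-fields $\GC_s$ increase to $\GC_t$. Also $p(t)$ is $\GC_t$-measurable for a.e. $t$, by Lebesgue's differentiation theorem. This proves \eqref{cons}.

(ii) Take a predictable version of $p$. By \eqref{cons}, it is uniformly H\"older in $x$. First use \eqref{strat} with a fixed $k$. Apply Lemma \ref{lemlln} (iii) conditionally on the signal. Since $a^k$ carries the exact current, $\rho$ solves the limiting equation. Hence $\Xi^L$ converges in probability to
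\[
(\rho,\VC(\rho,p),W^k),\qquad W^k=\tfrac12\rho E_\rho|a^k(\rho,p,\cdot)|^2 .
\]
Let $U^k$ be the corresponding solution of \eqref{bw}. As $k\to\infty$, $W^k\to\WC(\rho,p)$ uniformly, so $\nabla U^k\to\nabla U$ uniformly, and both convergences are uniform in the signal.

Given $\GC_t$, the past of the particles is independent of the future of the signal. So for a.e. $t$ the forecasts are $\rho^L=\rho$ and $p^L=\E[\nabla U^k(t)\,|\,\GC_t]$. The latter does not depend on $L$, and tends to $p$ as $k\to\infty$ by \eqref{cons}. From \eqref{loceq} and Proposition \ref{propfam} we get, for each $\de$,
\[
\limsup_{k\to\infty}h(0)\le C\de,\qquad\limsup_L\int_0^T\nn z^2dt\le C .
\]

Let $\al'_j$ be arbitrary deviations. As $\bar a_j$ minimizes $\ell(\cdot,z_j)$,
\[
\ell(\al'_j,z_j)-\ell(\al_j,z_j)\ge-(C+|z_j|)\,|\al_j-\bar a_j| .
\]
Apply Propositions \ref{propvar} and \ref{proptag} with $s=0$ and $s'=T$. Use H\"older's inequality with exponents $4,2,4$ for the factors $\La_j$, $C+|z_j|$ and $|\al_j-\bar a_j|$. We obtain
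\[
\limsup_LL^{-d}\sum_j(J_j-J_j(\al_j'))\le C\big(\de+h(0)^{1/2}\big).
\]
By symmetry, all agents have the same maximal gain, and $N/L^d\to\int\rho_0>0$. Choose the $\al_j'$ nearly optimal. Then the maximal gain tends to zero as $L\to\infty$ and then $k\to\infty$, because $\de$ is arbitrary. A diagonal choice of $k_L$ proves (ii).

(iii) This follows from (i), (ii) and Theorem \ref{thex}.
\end{proof}

\begin{remark}
Equations \eqref{fw} and \eqref{bw} give $\frac d{dt}\int\rho U=-\int(W+\rho\bar F)$. So along a convergent sequence of profiles the mean cost $N^{-1}\sum_jJ_j$ tends to $\E\int\rho_0U(0)/\int\rho_0$.
\end{remark}

In \cite{KLY}, the equilibrium strategies are feedbacks on time and on the agent's own position. Under exclusion such strategies fail.

\begin{theorem}\label{thpos}
Suppose that the profiles $\al_{j,e}=a_e(t,X_j)(1-\eta^j(e))$, with fixed continuous functions $a_e$, are asymptotically Nash. Then $a\equiv0$, and the limiting value $U$ is constant in $x$. In particular, no such sequence exists if $G(\cdot,\mu)$ is nonconstant for every $\mu$.
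\end{theorem}

\begin{proof}
By Lemma \ref{lemlln} (iii), $\Xi$ is deterministic, so $\rho^L=\rho$ and $p^L=\nabla U$. Combine \eqref{h0} with \eqref{loceq} and let $\de\to0$. By continuity, at every point of $Q$,
\[
\hat a\big(\xi_\rho^{\nabla U}(\eta,e)\big)=a_e\,(1-\eta(e))\qquad\text{for a.e. }\eta .
\]
Suppose that $U(t,\cdot)$ is not constant. Its gradient is continuous and vanishes at a maximum. So there are points $x_i$ at which $p_i=\nabla U(t,x_i)$ is nonzero and tends to zero. We may assume that $p_i/|p_i|\to p$ and $r_i=\rho(t,x_i)\to r$.

Fix $\de$. Local fluxes are bounded, so $\hat a(\zeta^{p_i}_{r_i})=-\zeta^{p_i}_{r_i}$ for large $i$. Thus $\zeta^{p_i}_{r_i}(\cdot,e)$ is within $C\de|p_i|$ of a multiple of $1-\eta(e)$, in mean square at density $r_i$. Divide by $|p_i|$, let $i\to\infty$, and then let $\de\to0$. We find that each $\xi^p_r(\cdot,e)$ is a multiple of $1-\eta(e)$, which contradicts Proposition \ref{propnc}. Hence $\nabla U\equiv0$ and $a\equiv0$.
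\end{proof}

\begin{remark}
We obtain no rate of convergence. We do not claim that solutions are unique, and we do not determine which weak solutions are limits of exact equilibria. Unbounded efforts and several classes of agents are not treated.
\end{remark}

\section{Bibliographical notes}\label{secbib}

Approximate equilibria built from MFG solutions go back to \cite{HMC}. The general Markov setting and the use of tagged particles in it are from \cite{KLY}. Convergence of closed-loop equilibria under monotonicity was proved in \cite{CDLL}. The form of Theorem \ref{thmain} is modelled on \cite{La} and \cite{LLF}. From these papers we take random weak solutions, the public signal, and the idea of averaging changes of measure over the deviating agent.

Local couplings have been derived from interactions of shrinking range, see \cite{Ca} and \cite{FGL}. In those works each agent still averages over many others. For MFG systems with congestion and with nonlinear mobilities, see \cite{AP} and \cite{BDMW}.

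The equilibrium theory of the tagged particle is due to Kipnis and Varadhan \cite{KV}, see also \cite{Sp} and \cite{LOV}. Out of equilibrium, the colouring of particles and the appearance of $S(\rho)$ are due to Quastel \cite{Q}. The generator of a typical uncontrolled particle, which is the linear part of \eqref{bw} for $V=0$, was found by Rezakhanlou \cite{Re}. Large deviations for the trajectories were obtained in \cite{QRV} for $d\ge3$. Prescribed weak drifts are treated in \cite{Er}, and the inaccuracy of mean-field closures for mixtures is discussed in \cite{MJB}. None of these works involves strategic agents.

Proposition \ref{propcell} is a tagged particle version of the approximation at the heart of Varadhan's nongradient method \cite{Va}, \cite{Q}. The averaging of conditional expectations in its proof is a device from that method, and appears in a similar form in \cite{GGM}. Lemma \ref{lemflux} is a variant of the usual Feynman-Kac and entropy bounds \cite{KL}. Transport by a mobile cluster of holes is familiar from kinetically constrained models \cite{GLT}. The comparison of a profile with the best reply to its own value is the policy improvement principle of dynamic programming.

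\end{document}
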